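\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ra}{\rightarrow}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Sums of three cubes]{Weak approximation for sums of three rational cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Brauer--Manin obstruction is the only obstruction to weak approximation on the surface $x^3+y^3+z^3=Dw^3$, for every nonzero rational number $D$. For all diagonal cubic surfaces with a point over a number field, we reduce weak approximation to its analog for zero-cycles.
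\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a smooth cubic surface over a number field $k$, with $X(k)\neq\emptyset$. Which adelic points of $X$ are limits of rational points? They must be orthogonal to the Brauer group, and Colliot-Th\'el\`ene and Sansuc conjectured that this suffices \cite{CTS80}. When $X$ contains a line over $k$, the conjecture follows from work of Salberger and Skorobogatov \cite{SS}. Surfaces of Picard rank one have no conic bundle structure, and much less is known about them. Swinnerton-Dyer \cite{SDwa} showed that the closure of $X(k)$ is a finite union of products of local sets. This allows one to verify the conjecture for an individual surface, by searching for a point in each product that the Brauer group permits. It does not guarantee that the search succeeds.

Diagonal surfaces are the traditional test case. Their Brauer--Manin obstruction was computed in \cite{Manin,CTKS}. Cassels \cite{Cassels} and Heath-Brown \cite{HB} found failures of weak approximation on
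$$X_D:\quad x^3+y^3+z^3=Dw^3$$
for $D=3$ and $D=2$. Methods based on Selmer groups address the existence of a rational point \cite{SDsol,CTSk}. Here we take up the distribution of the points, and prove the conjecture for the whole family $X_D$. These surfaces have Picard rank one unless $D$ is a cube.

\begin{theo}
\label{theo:main}
For every $D\in\bQ^{\times}$, the set $X_D(\bQ)$ is dense in the Brauer--Manin set $X_D(\mathbf{A}_{\bQ})^{\Br}$.
\end{theo}

\begin{coro}
\label{coro:three}
Write $D=3^aD'$ with $D'$ a $3$-adic unit. If $D'\not\equiv\pm1\pmod 9$ then $X_D(\bQ)$ is dense in $X_D(\bR)\times\prod_{p\neq3}X_D(\bQ_p)$.
\end{coro}

We first construct zero-cycles with prescribed local invariants, and then convert them to rational points. The second step works for all diagonal surfaces:

\begin{theo}
\label{theo:criterion}
Let $X$ be a smooth diagonal cubic surface over a number field $k$ with $X(k)\neq\emptyset$, and $S$ a finite set of places. A point $(x_v)\in\prod_{v\in S}X(k_v)$ is in the closure of $X(k)$ if and only if there is a zero-cycle on $X$ that is rationally equivalent to $x_v$ over $k_v$, for each $v\in S$.
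\end{theo}

The paper is organized as follows. Section~\ref{sect:back} collects the results on zero-cycles and Brauer groups that we use. Section~\ref{sect:con} presents three constructions that preserve approximability. They are combined in Section~\ref{sect:cycles} to prove Theorem~\ref{theo:criterion}. In Section~\ref{sect:SB} we produce zero-cycles on $X_D$ from three-torsion classes on plane sections. Theorem~\ref{theo:main} and its corollary are proved in Section~\ref{sect:application}. Section~\ref{sect:extensions} records what the method gives, and what it leaves open, for other surfaces.

\section{Arithmetic background}
\label{sect:back}

\subsection{Zero-cycles}
\label{subsect:E}
Write $A_0\subset\CH_0$ for the classes of degree zero. Conjecture (E) for a smooth projective geometrically integral variety $W$ over a number field $k$ goes back to \cite{CTS81}; see \cite[Conj.~1.2]{HW}. We need only the following consequence:
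\begin{itemize}
\item[$(*)$] Given classes $z_v\in\CH_0(W_{k_v})$, for all places $v$, with $\sum_v\inv_v\alpha(z_v)=0$ for each $\alpha\in\Br(W)$, and an integer $m\ge1$, there is a $z\in\CH_0(W)$ with $z-z_v\in m\CH_0(W_{k_v})$ for all finite $v$.
\end{itemize}

\begin{theo}[{\cite[Th.~1.4]{HW}}]
\label{theo:HW}
Suppose that $W\ra\bP^1$ is dominant, with generic fiber birational to a torsor under a torus. Then $W$ satisfies $(*)$.
\end{theo}
Our fibers will be birational to Severi--Brauer surfaces. For these, the method is due to Salberger \cite{Sal} and to Colliot-Th\'el\`ene and Swinnerton-Dyer \cite{CTSD}.

\subsection{Brauer classes}
\label{subsect:brauer}
Let $K$ be a field of characteristic zero containing a primitive cube root of unity $\omega$. Write $(a,b)$ for the cubic symbol algebra. By \cite[\S45]{Manin}, the classes
$$\cA_0=\Bigl(D,\frac{x+\omega y}{x+y}\Bigr),\qquad \cA_1=\Bigl(D,\frac{x+z}{x+y}\Bigr)$$
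are unramified on $X_D$, and generate $\Br(X_{D,K})/\Br(K)$.

For a smooth projective geometrically rational surface over a $p$-adic field, a class in $A_0$ orthogonal to the Brauer group is zero. Moreover, $A_0=0$ in the case of good reduction \cite{Bloch,CT83}. Thus for a number field $k\ni\omega$ and a finite place $v$, the map
\begin{equation}
\label{eq:I}
I_v=(\inv_v\cA_0,\inv_v\cA_1):A_0(X_{D,k_v})\ra(\bZ/3)^2
\end{equation}
is injective. Its source is zero when $v\nmid3$ and $3\mid v(D)$.

\section{Approximation constructions}
\label{sect:con}

In this section and the next, $X=\{F=0\}\subset\bP^3$ is a smooth cubic surface over a number field $k$, with $X(k)\ne\emptyset$. There is a dominant rational map $\varphi:\bA^2\dashrightarrow X$ over $k$ \cite{Kollar}, so $X(k)$ is Zariski dense. Fix a finite nonempty set of places $S$ and put $k_S=\prod_{v\in S}k_v$.

\subsection{Approximable tuples}
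A {\em tuple} of degree $d$ is an \'etale $k_S$-algebra $E$ of constant rank $d$, together with a point $P\in X(E)$. Tuples are added by taking products of algebras. A tuple is {\em approximable} if there are \'etale $k$-algebras $L_j$, isomorphisms $L_j\otimes k_S\simeq E$, and points $P_j\in X(L_j)$ converging to $P$. Note that $L_j$ is dense in $E$. Sums of approximable tuples are approximable. Those of degree one form the closure
$$H=\overline{X(k)}\subset X(k_S).$$

Geometric conditions on tuples are imposed on each factor of $E$. We say that $a+b+c$ is a {\em line section} if it is cut out by a line not contained in $X$, and then write $c=a\circ b$. The pair $(a,b)$ is {\em transverse} if $a,b,c$ are distinct.

Two consequences of the implicit function theorem over local fields are used without comment. A nonempty open set of local points on a smooth irreducible variety is Zariski dense, so it contains general points. The fibers of a finite \'etale morphism over sufficiently close local points have isomorphic algebras and close points.

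\begin{lemm}
\label{lemm:open}
The approximable points form an open and closed subset of $X(E)$.
\end{lemm}
\begin{proof}
The set is closed by definition. Let $P$ be approximable and put
$$\Phi(x,a,b)=\varphi(a)\circ(\varphi(b)\circ x).$$
Choose $b\in E^2$ such that $\varphi$ is \'etale at $b$ and $(P,\varphi(b))$ is transverse. Then $\Phi$ is defined at $(P,b,b)$ with value $P$, and $a\mapsto\Phi(P,a,b)$ is \'etale at $b$. So each point near $P$ equals $\Phi(P,a,b)$ for some $a$ near $b$. It is the limit of $\Phi(P_j,a_j,b_j)$, where $a_j,b_j\in L_j^2$ tend to $a,b$.
\end{proof}

\subsection{Secants and tangents}
The first two constructions are classical. For their use in approximation problems, see \cite{SDwa,Tian}. For the third point of a pair of conjugate points moving in rational families, see \cite{Manin} and \cite[\S3.2]{HKT}.

\

\noindent
{\bf Construction I:}
Suppose that an approximable tuple of degree two consists of distinct geometric points, spanning a line not contained in $X$. By continuity, the third point on this line is in $H$. It follows that
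\begin{equation}
\label{eq:secant}
a,b\in H,\quad a+b+c\text{ a line section}\quad\Longrightarrow\quad c\in H.
\end{equation}
Indeed, at places where $a=b$, Lemma~\ref{lemm:open} lets us move $b$ along an arc tangent to the given line, and pass to the limit.

\

\noindent
{\bf Construction II:}
Call $x'$ a {\em tangential} of $x$ if $2x+x'$ is a line section. Every tangential of an approximable $P\in X(E)$ is approximable. This holds because tangent lines form a Zariski locally trivial $\bP^1$-bundle over $X$, so a tangent line at $P$ is a limit of tangent lines at the $P_j$ defined over $L_j$.

\begin{lemm}
\label{lemm:all}
If one tangential of $x\in X(k_S)$ is in $H$ then all of them are.
\end{lemm}
\begin{proof}
Let $x'\in H$ and $x''$ be tangentials of $x$. Take a general $o\in X(k)$ and put $y=o\circ x$. The tuple $x+y$ is approximable, by weak approximation for lines through $o$. The variety of pointed tangent lines is irreducible and dominates $X$ via the tangential. As $y$ is general, it therefore has a tangential $y'$ outside the tangent planes at $x'$ and $x''$.

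By Constructions II and I, the points $x'\circ y'$ and $x''\circ y'$ are in $H$. Applying \eqref{eq:secant} twice gives $y'\in H$ and then $x''\in H$.
\end{proof}

Let $\tH\subset X(k_S)$ be the set of points whose tangentials are in $H$. It contains $H$. It is open and closed, since a tangential may locally be chosen to vary continuously with the point.

\begin{lemm}
\label{lemm:tH}
\begin{enumerate}
\item If $a,b\in\tH$ and $a+b+c$ is a line section then $c\in\tH$.
\item If a tangential $x'$ of $x$ is in $\tH$ then $x\in\tH$.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) After a perturbation, $(a,b)$ is transverse, so it lies on a smooth plane section. On this curve, the tangentials of $a,b,c$ form a line section. Apply \eqref{eq:secant}.

(2) After a perturbation, $x$ is on no line of $X$ and $x'\ne x$. The tangent plane at $x$ cuts out an irreducible cubic, singular only at $x$. Its tangent line at $x'$ meets it again in a point $x''\neq x$. Then $x''$ is a tangential of $x'$, so it is in $H$. It is also a tangential of $x$.
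\end{proof}

\subsection{Tangent rational curves}
Lowering the degree of a closed point by residual intersections goes back to Coray \cite{Coray}. Twisted cubics tangent to $X$ along a point of degree four appear in \cite[\S4]{AS}. We need curves of all degrees, with control on their degenerations.

Write $F(\cdot,\cdot,\cdot)$ for the symmetric trilinear form of $F$. Consider data consisting of nonzero vectors $P_1,\ldots,P_d,o$ on which $F$ vanishes, and distinct scalars $t_1,\ldots,t_d$, with $d\ge2$. Put
$$M_{ij}=\frac{F(P_i,P_i,P_j)}{t_i-t_j}\quad(i\ne j),\qquad M_{ii}=0.$$
If $M$ is invertible, solve $\sum_jM_{ij}c_j=-F(P_i,P_i,o)$ and set
$$\gamma(t)=o+\sum_i\frac{c_iP_i}{t-t_i},\qquad f(t)=\prod_i(t-t_i).$$
The linear equations imply that $F(\gamma(t))$ has at most simple poles. It vanishes at infinity, so
$$F(\gamma(t))=g(t)/f(t),\qquad g(t)=\alpha t^{d-1}+\cdots,\qquad \alpha=3\sum_ic_iF(o,o,P_i).$$
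The data are {\em good} if
\begin{itemize}
\item $M$ is invertible;
\item $g$ is separable of degree $d-1$ and prime to $f$;
\item $\gamma$ does not vanish at the roots of $g$.
\end{itemize}
This is a Zariski open condition. For good data, $\gamma:\bP^1\ra\bP^3$ has degree $d$ and
\begin{equation}
\label{eq:contact}
\gamma^*X=2\sum_i[t_i]+[\infty]+\{g=0\}.
\end{equation}
The images of the roots of $g$ are the {\em residual} points.

\

\noindent
{\bf Construction III:}
The formulas are symmetric in the indices, so they apply to a tuple $(E,P)$ of degree $d$, a generator of $E$ over $k_S$, and a point $o\in X(k_S)$. Suppose that $(E,P)$ is approximable, $o\in H$, and the data are good. Then the residual tuple $(k_S[t]/(g),\gamma)$, of degree $d-1$, is approximable. To see this, apply the same formulas to nearby data over $L_j$ and $k$.

\begin{lemm}
\label{lemm:glue}
Over a local field of characteristic zero, let $(A,t_A,o)$ and $(J,t_J,o)$ be good data, with residuals $A'$ and $J'$. Assume that $\alpha_A+\alpha_J\neq0$. Then $(A+J,(t_A+T,t_J),o)$ is good for $|T|$ large. Its residual has the same algebra as $A'+o+J'$, and converges to it as $|T|\ra\infty$.
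\end{lemm}
Rescaling $t_A$ rescales $\alpha_A$, so the assumption can always be arranged.
\begin{proof}
The matrix tends to the block sum of $M_A$ and $M_J$. So it is invertible for large $T$, and the $c_i$ are regular in $1/T$, with limits those of $A$ and $J$. For the resulting curve $\gamma_T$ we have
$$\gamma_T(t)\ra\gamma_J(t),\qquad\gamma_T(t+T)\ra\gamma_A(t),\qquad T\,F(\gamma_T(T\xi))\ra\frac{\alpha_J}{\xi}+\frac{\alpha_A}{\xi-1}.$$
Each expression is regular at $1/T=0$, away from the poles of its limit. The last limit has a simple zero at $\xi=\alpha_J/(\alpha_A+\alpha_J)\neq0,1$, and $\gamma_T(T\xi)\ra o$ near this zero.

Simple zeros persist, with their fields of definition. We obtain
$$(\deg J-1)+(\deg A-1)+1$$
distinct simple roots of $g_T$, away from the poles and zeros of $\gamma_T$. By the degree bound there are no others.
\end{proof}

\begin{lemm}
\label{lemm:good}
General data are good, for each $d\ge2$. For $d=2,3$, the same holds for general data on any smooth plane section $C$; the residual points are then distinct from each other and from $o$.
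\end{lemm}
\begin{proof}
The parameter spaces are irreducible, so one example over an algebraically closed field suffices. Let $h$ be the class of a line on $C$, and take general $P_i,o\in C$.

For $d=2$, there is a smooth conic cutting out $2P_1+2P_2+o+r$, where $r$ is a fourth point. For $d=3$, take a general $r_1$ and define $r_2$ by
$$2P_1+2P_2+2P_3+o+r_1+r_2\sim3h.$$
This divisor is the base locus of a pencil of cubics containing $C$. No subdivisor has class $h$, so all members are irreducible. Resolving the pencil gives an elliptic surface of Euler number $12$. A member can be singular at a base point only at some $P_i$, and there is one such member for each $i$. These give three fibers of type $I_2$ or $III$, contributing at most $9$. So the pencil has a rational member that is smooth at all base points.

In either case, parametrize the curve so that $\infty\mapsto o$ and $t_i\mapsto P_i$. Partial fractions put the parametrization in the form $\gamma$, and \eqref{eq:contact} holds. It remains to check that $M$ is invertible. Its off-diagonal entries are nonzero, which settles $d=2$. For $d=3$, a nonzero vector $(c_i)$ in the kernel would have all entries nonzero. Then $\sum c_iP_i/(t-t_i)$ would be a conic tangent to $C$ at each $P_i$, contradicting $2(P_1+P_2+P_3)\not\sim2h$.

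Finally, Lemma~\ref{lemm:glue} over $\bC$ passes from $d$ to $d+2$.
\end{proof}

\section{From zero-cycles to points}
\label{sect:cycles}

\subsection{Cancellation}

\begin{prop}
\label{prop:cancel}
Let $x\in X(k_S)$. If there is a tuple $J$ such that $J$ and $x+J$ are both approximable then $x\in\tH$.
\end{prop}
\begin{proof}
We prove the following by induction on $d=\deg J$:
\begin{quote}
If $x\neq y$, $x+y+c$ is a line section, and $J$ and $x+y+J$ are approximable, then $c\in\tH$.
\end{quote}
The proposition follows on taking a general $y\in X(k)$ and applying Lemma~\ref{lemm:tH}(1). Throughout, Lemma~\ref{lemm:open} allows us to perturb $x$, $y$, and $J$. The case $d=0$ is Construction I.

Let $d=1$, so that $J$ is a point $j\in H$. We may assume that $x,y,j$ are general points of a smooth plane section $C$. Choose a general $o\in C(k_S)$ close to $j$; it is in $H$. Apply Construction III to $x+y+j$ and $o$, and Construction I to the residual pair. This gives a point $r\in H$ on $C$ with
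$$r\sim2(x+y+j)+o-2h.$$
The tangential $j'\sim h-2j$ is in $H$. Hence so is
$$o\circ(r\circ j')\sim2x+2y-h\sim h-2c,$$
which is a tangential of $c$.

Let $d\ge2$ and put $A=x+y$. Take $A$, $J$, $o\in H$, and the parameters $t_A,t_J$ to be general. Then Lemma~\ref{lemm:glue} applies at each $v\in S$, and $x,y,o$ span a plane meeting $X$ in a smooth curve $C$. The residual of $A$ is a point $a\neq o$ on $C$, with $a\sim2h-2x-2y-o$.

By Construction III, the residual $J'$ of $J$ is approximable. So is $a+o+J'$, as a limit of residuals of $A+J$. Since $\deg J'=d-1$, induction gives $a\circ o\in\tH$. But $a\circ o\sim h-2c$ is a tangential of $c$. Thus $c\in\tH$ by Lemma~\ref{lemm:tH}(2).
\end{proof}

\subsection{Rational equivalence}
Let $N_v$ be the free abelian group on isomorphism classes of pairs $(K,p)$, where $K/k_v$ is a finite extension and $p\in X(K)$. Tuples are effective elements of $N=\bigoplus_{v\in S}N_v$. Let $Q$ be the quotient of $N$ by the subgroup of differences of approximable tuples.

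\begin{lemm}
\label{lemm:rat}
The homomorphism $N_v\ra Q$ factors through $\CH_0(X_{k_v})$.
\end{lemm}
\begin{proof}
{\em Step 1: The class of $(K,p)$ in $Q$ is locally constant in $p$.}
Realize $K$ as a completion of a finite extension $k'/k$. Choose a line over $k'\otimes k_S$, transverse to $X$, whose component over $K$ passes through $p$. By weak approximation for lines over $k'$, it cuts out an approximable tuple. This has $(K,p)$ as a summand, and remains approximable when $p$ is moved slightly.

{\em Step 2: Let $C$ be a smooth projective curve over $k_v$, with a morphism to $X$ and a finite morphism to $\bP^1$. Its \'etale fibers over points $s_0,s_1\in\bP^1(k_v)$ have the same class in $Q$.}
Spread out $C$ and the two morphisms over a smooth $k$-variety, so that they are the fiber over a $k_v$-point. This point is a limit of $k_v$-points with coordinates algebraic over $k$. By Step 1, we may therefore assume that $C$ and the morphisms are defined over a number field $k'$, with $k\subset k'\subset k_v$.

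Write $k'\otimes k_S=k_v\times R$ and choose $r\in\bP^1(R)$ with \'etale fiber. The points $(s_0,r)$ and $(s_1,r)$ are limits of points in $\bP^1(k')$, so their fibers are approximable tuples. Now subtract one from the other.

{\em Step 3: If $p\in X(K)$ and $[K':K]=e$ then $(K',p)=e(K,p)$ in $Q$.}
Apply Step 2 to $C=\bP^1_K$, mapped constantly to $p$. For the map to $\bP^1$ take a quotient of coprime separable polynomials of degree $e$, one defining $K'$ and the other split. Thus $N_v\ra Q$ factors through the group of zero-cycles.

{\em Step 4: Step 2 holds for arbitrary fibers, counted with multiplicities.}
Approach $s_0$ by points with \'etale fibers. There are finitely many \'etale $k_v$-algebras $E$ of given degree, and $X(E)$ is compact. So along a subsequence, these fibers have a fixed algebra $E$ and converge in $X(E)$. The zero-cycle underlying the limit is the image of the fiber over $s_0$. Now apply Steps 1 and 3, and do the same for $s_1$. Differences of such fibers generate rational equivalence.
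\end{proof}

\begin{prop}
\label{prop:tangential}
Let $x\in X(k_S)$. If a zero-cycle $z$ on $X$ is rationally equivalent to $x_v$ for each $v\in S$ then $x\in\tH$.
\end{prop}
\begin{proof}
Closed points of $X$ give approximable tuples, so $z$ vanishes in $Q$. By Lemma~\ref{lemm:rat}, so does $x$. This means that $x+J=J_1$ in $N$, with $J$ and $J_1$ approximable. Apply Proposition~\ref{prop:cancel}.
\end{proof}

\subsection{Diagonal surfaces}
To compare $\tH$ with $H$ we use a variant of Manin's composition of classes of points \cite{Manin}.

\begin{prop}
\label{prop:diag}
If $X$ is diagonal and $\omega\in k$ then $\tH=H$.
\end{prop}
\begin{proof}
For three points on a smooth plane section we have
\begin{equation}
\label{eq:medial}
(b\circ a)\circ(b\circ c)=b'\circ(a\circ c),
\end{equation}
where $b'$ is the tangential of $b$ on that curve. Say that $a,b\in\tH$ are {\em linked} if they are transverse and $a\circ b\in H$; this is an open condition. Let $H_a$ be the closure of the set of points linked to $a$. If $b$ is linked to $a$ and to a general $c$, then \eqref{eq:medial} and \eqref{eq:secant} show that $a$ is linked to $c$. Hence $H_a=H_b$ for linked points.

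Let $U\subset\tH$ be the dense open set of points with no component on a line of $X$. The tangentials of $a\in U$ form a compact subset of the open set $H$. So $a$ is linked to all nearby points transverse to it. Consequently $a\in H_a$, and $\pi(a):=H_a$ is locally constant on $U$. Transverse points $a,b\in U$ with $\pi(a)=\pi(b)$ are linked, because $b\in H_a$ and $H$ is closed.

Define a commutative operation on $G=\pi(U)$ by
$$\pi(a)+\pi(b)=\pi(a\circ b),$$
for transverse pairs with $a,b,a\circ b\in U$. It is well defined by \eqref{eq:medial} for general triples, together with local constancy. The set $H\cap U$ is one fiber of $\pi$; call its image $0$. For $\lambda,\mu,\nu\in G$ the definitions give $\lambda+0=\lambda$, $\lambda+\lambda=0$, and $\lambda+(\lambda+\mu)=\mu$. Also, \eqref{eq:medial} gives $(\lambda+\mu)+(\lambda+\nu)=\mu+\nu$. Therefore
$$(\mu+\lambda)+\nu=(\lambda+(\lambda+\mu))+(\lambda+\nu)=\mu+(\lambda+\nu),$$
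and $G$ is an $\bF_2$-vector space.

Let $\rho_i$ multiply the $i$th coordinate by $\omega$. These automorphisms are defined over $k$, so they act linearly on $G$. If $\sigma$ is $\rho_i$ or $\rho_i\rho_j$ with $i\ne j$, it has just two eigenvalues on $k^4$. So $a+\sigma a+\sigma^2a$ is a line section for general $a$, and
$$1+\sigma+\sigma^2=0\quad\text{on }G.$$
Consider a simultaneous eigenvector in $G\otimes\bF_4$. The eigenvalues of all $\rho_i$ and $\rho_i\rho_j$ are primitive cube roots of unity. Hence the four $\rho_i$ have the same eigenvalue, contradicting $\rho_1\rho_2\rho_3\rho_4=1$. Thus $G=0$ and $U\subset H$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:criterion}}
The map $\Phi$ in Lemma~\ref{lemm:open} shows that nearby points of $X(k_v)$ are joined by a rational curve, and so are rationally equivalent. This proves necessity. When $\omega\in k$, sufficiency follows from Propositions~\ref{prop:tangential} and \ref{prop:diag}.

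Otherwise, let $L=k(\omega)$. After a perturbation, all coordinates of $x$ are nonzero. By the previous case, $x$ is in the closure of $X(L)$ in $X(L\otimes k_S)$, hence so is $\rho_4x$. Thus $(L\otimes k_S,\rho_4x)$ is an approximable tuple of degree two. Its geometric points are $\rho_4x$ and $\rho_4^2x$, and the third point on their line is $x$. Construction I gives $x\in H$.\qed

\section{Applying a Severi--Brauer fibration}
\label{sect:SB}

Let $k$ be a number field containing $\omega$, let $D\in k^\times$ be a noncube, and put $X=X_D$ and $L=k(\sqrt[3]{D})$.

\subsection{The fibration}
Put
$$s=-\frac{u(u+3)}{3u+8},\qquad g=8su=-\frac{8u^2(u+3)}{3u+8}.$$
Let $W\ra\bP^1_u$ be a smooth projective compactification of the threefold
$$W^\circ:\quad N_{L/k}(\eta)=g(u)\neq0.$$
A value of $u$ with $g(u)\neq 0,\infty$ lifts to $W^\circ$ exactly when $(D,g(u))=0$.

\begin{lemm}
\label{lemm:BrW}
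Modulo $\Br(k)$, each class in $\Br(W)$ equals $(D,u^i(u+3)^j)$ for some $i,j\in\bZ/3$.
\end{lemm}
\begin{proof}
The generic fiber is birational to a Severi--Brauer surface, so the class comes from some $\beta\in\Br(k(u))$. Away from $u=0,-3,-8/3,\infty$, the fibers of $W^\circ$ are geometrically integral, so $\beta$ is unramified there.

At each of these four points, multiply $g$ by a cube so that it vanishes to order one or two. Then $N_{L/k}(\eta)=0$ is a divisor of multiplicity one over the point, with field of constants $L$. So the residue of $\beta$ is split by $L$, i.e., it is a power of $D$. By the Faddeev exact sequence, $\beta$ differs by a constant from some $(D,u^a(u+3)^b(3u+8)^c)$. The relation $(D,g)=0$ eliminates the last factor.
\end{proof}
This proof is valid over any field of characteristic zero containing $\omega$.

\subsection{A family of zero-cycles}
On the plane $x+y=s(x+z)$ use the coordinates $m=2(x+y+z)$, $b=x+z$, and $w$. Since
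$$x^3+y^3+z^3=(x+y+z)^3-3(x+y)(x+z)(y+z),$$
the plane cuts out the smooth curve
$$C:\quad m^3-24s\,mb^2+24s(1+s)b^3=8Dw^3$$
over $k(u)$. Let $Z\ra\bP^1_u$ be the cyclic cover $\theta^3=g(u)$, with generator $\sigma:\theta\mapsto\omega\theta$. Using $u^2+3u+s(3u+8)=0$, one checks that the roots $m/b$ of the left side are
$$\mu_i=\omega^i\theta+\frac{8s}{\omega^i\theta},\qquad i=1,2,3.$$
They give flexes $P_1,P_2,P_3$ of $C$ on the line $w=0$, permuted cyclically by $\sigma$. The divisor $\tau=P_1-P_2$ satisfies
$$\sigma\tau-\tau=3P_2-(P_1+P_2+P_3)=\dv(\psi),\qquad\psi=\frac{m-\mu_2b}{2w},$$
and $\psi\cdot\sigma\psi\cdot\sigma^2\psi=D$.

Over $K=k(W)$ the symbol $(D,g)$ vanishes, so $D$ is the norm of some $e\in K(\theta)$. By Hilbert's Theorem 90, $\psi/e=\chi/\sigma\chi$ for a function $\chi$ on $C_{K(\theta)}$. Thus
$$\Delta=\tau+\dv(\chi)$$
is a divisor of degree zero on $C_K$. Its closure in $W\times X$ induces homomorphisms
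$$\Delta_*:\CH_0(W)\ra A_0(X),$$
compatible with field extensions. For $\cA\in\Br(X)$, the class $\cA(\Delta)\in\Br(K)$ is unramified, since $X$ is proper. Its value on a zero-cycle $z$ of $W$ is $\cA(\Delta_*z)$.

\begin{lemm}
\label{lemm:pull}
We have $\cA_1(\Delta)=0$. Modulo $\Br(k)$, we have $\cA_0(\Delta)=(D,u^i(u+3)^j)$ for some $(i,j)\neq(0,0)$.
\end{lemm}
\begin{proof}
The function $\phi_1=(x+z)/(x+y)$ is constant on $C$ and $\deg\Delta=0$, which gives the first assertion.

For the second, first let $D$ be an indeterminate and work over $k(D)$. Lemma~\ref{lemm:BrW} gives
\begin{equation}
\label{eq:generic}
\cA_0(\Delta)=\beta+(D,u^i(u+3)^j),\qquad\beta\in\Br(k(D)).
\end{equation}
This identity specializes to our given value of $D$. Indeed, $X$, $\cA_0$, $C$, and $W^\circ$ have good reduction there, and $\Delta$ specializes to a divisor in the class of $\tau$. The class $\beta$ is unramified there because the other two terms are, and the fiber of $W^\circ$ is geometrically integral. So it suffices to exclude $(i,j)=(0,0)$ in \eqref{eq:generic}.

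Suppose that $(i,j)=(0,0)$. Extend $k$ to $\bar k$, which kills $\beta$, and adjoin $\theta$. The generic fiber of $W^\circ\ra\bP^1$ then has a rational point. With $\phi_0=(x+\omega y)/(x+y)$, we obtain
$$\bigl(D,\phi_0(P_1)/\phi_0(P_2)\bigr)=0\quad\text{in }\Br(\bar k(Z)(D)).$$
The $P_i$ do not depend on $D$; they are morphisms from $Z$ to the curve $Y=\{x^3+y^3+z^3=0\}$. The residue at $D=0$ shows that $\phi_0(P_1)/\phi_0(P_2)$ is a cube in $\bar k(Z)$. Also, $\phi_1(P_1)=\phi_1(P_2)$.

The lines $x+y$, $x+\omega y$, $x+z$ are tangent to $Y$ at three noncollinear flexes. So the classes $\frac13\dv(\phi_0)$ and $\frac13\dv(\phi_1)$ are a basis of $\Pic(Y)[3]$, and $P_1^*=P_2^*$ on this group. Taking a flex as origin, it follows that $P_1-P_2:Z\ra Y$ factors through multiplication by three. Its degree is therefore divisible by $9$.

On the other hand, $s$ has degree six on $Z$ and degree three on $Y$, so $\deg P_i=2$. Since $P_1+P_2=-P_3$, the parallelogram law gives
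$$\deg(P_1-P_2)=2\cdot2+2\cdot2-2=6,$$
a contradiction.
\end{proof}

\subsection{Local invariants}
Let $\Sigma$ be the set of places $v$ of $k$ such that either
\begin{itemize}
\item $v\nmid3$ and $3\nmid v(D)$; or
\item $k_v=\bQ_3(\omega)$ and $D\in3^{\pm1}k_v^{\times3}$.
\end{itemize}
We will use the following observation: for $a,b\in\bQ_p^\times$,
\begin{equation}
\label{eq:conj}
\sum_{v\mid p}\inv_v(a,b)=0,
\end{equation}
where $v$ runs over places of $\bQ(\omega)$. Indeed, conjugation preserves this sum but replaces the symbol by its negative.

\begin{lemm}
\label{lemm:local}
For $v\in\Sigma$, the invariants of $(D,u)$ and $(D,u+3)$ take all values in $(\bZ/3)^2$ on zero-cycles of degree zero on $W^\circ_{k_v}$.
\end{lemm}
\begin{proof}
Suppose that $v\nmid3$. It suffices to show that $(D,q)$ is nonzero on some such cycle, for each $q=u^i(u+3)^j$ with $(i,j)\ne(0,0)$.

Assume that, after rescaling $u$ and removing cubes, $g$ and $q$ reduce to functions that are independent modulo cubes over the algebraic closure of the residue field. By the Chebotarev theorem for curves, over a large finite field there are two points where $g$ is a nonzero cube, and $q$ is respectively a nonzero cube and a noncube. These lift to points of $W^\circ$ over an unramified extension of $k_v$. As $3\nmid v(D)$, the symbol $(D,q)$ has different invariants at the two points. Corestriction preserves invariants, so their difference gives the required cycle.

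The assumption holds if $v\nmid6$, as $0,-3,-8/3$ then have distinct reductions. If $v\mid2$, the functions reduce to $u(u+1)$ and $u^i(u+1)^j$, which are independent when $i\neq j$. After the substitution $u=8u'$ they reduce to $u'^2/(u'+1)$ and $u'^i$, which are independent when $i\neq0$.

Now suppose that $k_v=\bQ_3(\omega)$. We may take $D=3$. Put $\varpi=\sqrt{-3}$. Units congruent to $1$ modulo $9$ are cubes, and $\sqrt[3]{1+3\varpi}$ generates the unramified cubic extension. With \eqref{eq:conj} and $v(3)=2$, this gives
$$\inv_v(3,1+3a+3b\varpi)=\epsilon b\in\bZ/3\qquad(a,b\in\bZ_3),$$
for a fixed sign $\epsilon$. Modulo cubes, $g=(1+3/u)/(1+3u/8)$. Up to the factor $\epsilon$, the invariants are:
$$\begin{array}{c|ccc}
u & (3,1+3/u) & (3,1+3u/8) & (3,u)\\
\hline
1 & 0&0&0\\
1+3\varpi & 0&0&1\\
1+\varpi & -1&-1&*
\end{array}$$
All three values of $u$ lift to $W^\circ(k_v)$. The differences of these points have independent invariants.
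\end{proof}

\begin{prop}
\label{prop:global}
Given $\xi_v\in(\bZ/3)^2$ for $v\in\Sigma$, with sum zero, there is a $z\in A_0(X)$ with $I_v(z)=\xi_v$ for $v\in\Sigma$, and $I_v(z)=0$ at all other finite places.
\end{prop}
\begin{proof}
First let $\xi_v=(a_v,0)$. Take $(i,j)$ as in Lemma~\ref{lemm:pull}, and choose $e_1,e_2\in\bZ/3$ with $ie_1+je_2=1$. For $v\in\Sigma$, Lemma~\ref{lemm:local} gives a cycle $z_v$ of degree zero on which $(D,u)$ and $(D,u+3)$ have invariants $a_ve_1$ and $a_ve_2$. Put $z_v=0$ elsewhere.

By Lemma~\ref{lemm:BrW}, this family is orthogonal to $\Br(W)$. Theorem~\ref{theo:HW} gives a $z_W\in\CH_0(W)$ congruent to $z_v$ modulo $3$ at each finite place. Then $z=\Delta_*z_W$ has invariants $(a_v,0)$.

Let $\rho$ be the automorphism $y\mapsto\omega y$. Clearly $\rho^*\cA_1=\cA_1-\cA_0$. Since
$$(x+y)(x+\omega y)(x+\omega^2y)=Dw^3-z^3$$
is a norm from $L$, we also have $\rho^*\cA_0=\cA_0$. So $z-\rho_*z$ has invariants $(0,a_v)$. Every family $(\xi_v)$ is a sum of families of these two kinds.
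\end{proof}

\section{Application to sums of three cubes}
\label{sect:application}

Let $D\in\bQ^\times$, $X=X_D$ over $\bQ$, and $k=\bQ(\omega)$. The Fermat surface $X_1$ is rational over $\bQ$, so we may assume that $D$ is not a cube. It is then not a cube in $k$. As $X$ becomes rational over $\bQ(\sqrt[3]{D})$, the groups $A_0(X_{\bQ_p})$ are killed by $3$, and $A_0(X_{\bR})=0$.

\subsection{The place above three}
Write $D=3^aD'$ with $D'\in\bZ_3^\times$, and let $v_3$ be the place of $k$ above $3$. If $D'\equiv\pm1\pmod9$ then $D'$ is a $3$-adic cube. In this case either $v_3\in\Sigma$, or $D$ is a cube in $k_{v_3}$ and $I_{v_3}=0$.

Otherwise we use the cycle
$$z_0=[(0:1:-1:0)]-[(1:0:-1:0)],\qquad\cA_0(z_0)=(D,\omega).$$
By local class field theory, $(D,\omega)$ vanishes at $v_3$ if and only if $D^2$ is a norm from $\bQ_3(\zeta_9)$ to $\bQ_3$. This norm group is $3^{\bZ}\times(1+9\bZ_3)$. Thus
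\begin{equation}
\label{eq:z0}
\inv_{v_3}\cA_0(z_0)\neq0\quad\text{when }D'\not\equiv\pm1\pmod9.
\end{equation}

\begin{prop}
\label{prop:Q}
Let $z_p\in A_0(X_{\bQ_p})$ be given for each prime $p$, and write $z_v$ for its image over $k_v$ when $v\mid p$. If $\sum_v\inv_v\cA_0(z_v)=0$ then the $z_p$ come from a class in $A_0(X)$.
\end{prop}
\begin{proof}
Represent $z_p$ by a cycle avoiding the planes $x+y=0$ and $x+z=0$. Then $\cA_1(z_v)=(D,e)$ for all $v\mid p$, with the same $e\in\bQ_p^\times$. By \eqref{eq:conj}, the invariants of $\cA_1$ sum to zero over the places above each $p$. Hence $\sum_vI_v(z_v)=0$. For the same reason, $\cA_1$ vanishes on $z_{v_3}$, and on $z_0$ at $v_3$.

If $D'\not\equiv\pm1\pmod 9$, then by \eqref{eq:z0} we may subtract a multiple of $z_0$ to arrange that $I_{v_3}(z_{v_3})=0$. In all cases the family $I_v(z_v)$ is now supported on $\Sigma$, and has sum zero.

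By Proposition~\ref{prop:global} and the injectivity of \eqref{eq:I}, there is a $z\in A_0(X_k)$ equal to $z_v$ at each finite place. The class $-N_{k/\bQ}(z)$ has localizations $-2z_p=z_p$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}
Let $(x_p)_{p\le\infty}$ be orthogonal to $\Br(X)$ and fix $o\in X(\bQ)$. Orthogonality to the corestriction of $\cA_0$ shows that the classes $z_p=[x_p]-[o]$ satisfy the hypothesis of Proposition~\ref{prop:Q}. So they come from some $z\in A_0(X)$. Then $z+[o]$ is rationally equivalent to $x_p$ at every place, including the real one. Theorem~\ref{theo:criterion} now applies to every finite set $S$.\qed

\subsection{Proof of Corollary~\ref{coro:three}}
Given points $x_p$ for $p\ne3$, put $z_p=[x_p]-[o]$. By \eqref{eq:z0}, we may take for $z_3$ a multiple of $z_0$ such that the hypothesis of Proposition~\ref{prop:Q} holds. Conclude as before, with $3\notin S$.\qed

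\section{Extensions and other cubic surfaces}
\label{sect:extensions}

\subsection{Diagonal surfaces}
For a general diagonal surface we obtain only a conditional statement: the conjecture for rational points follows from the one for zero-cycles.

\begin{coro}
Let $X$ be a smooth diagonal cubic surface over a number field $k$, with a rational point $o$. If $X$ satisfies $(*)$ then $X(k)$ is dense in $X(\mathbf{A}_k)^{\Br}$.
\end{coro}
\begin{proof}
The degree $m$ of a unirational parametrization kills each $A_0(X_{k_v})$. At archimedean places $X$ is rational, so this group is zero. Given $(x_v)$ orthogonal to $\Br(X)$, take $z$ as in $(*)$. Then $z+(1-\deg z)[o]$ is rationally equivalent to $x_v$ for all $v$. Apply Theorem~\ref{theo:criterion}.
\end{proof}

The family in Section~\ref{sect:SB} uses flexes of $x^3+y^3+z^3=0$ that lie on different coordinate lines. For arbitrary diagonal coefficients these flexes are not defined over $k(\omega)$, and our construction does not establish $(*)$.

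\subsection{Arbitrary cubic surfaces}
Proposition~\ref{prop:tangential} holds for every smooth cubic surface with a rational point. It approximates the tangentials of local points that come from a global zero-cycle. To approximate the points themselves one needs the vanishing of the $\bF_2$-vector space $G$ in the proof of Proposition~\ref{prop:diag}. We have not determined $G$ for surfaces that are not diagonal.

\begin{thebibliography}{CTKS87}

\bibitem[AS26]{AS}
V.~Alexeev and S.~Schreieder.
\newblock Two proofs of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces, 2026.
\newblock \texttt{arXiv:2609.15930}.

\bibitem[Blo81]{Bloch}
S.~Bloch.
\newblock On the Chow groups of certain rational surfaces.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 14:41--59, 1981.

\bibitem[Cas85]{Cassels}
J.~W.~S. Cassels.
\newblock A note on the Diophantine equation $x^3+y^3+z^3=3$.
\newblock {\em Math. Comp.}, 44:265--266, 1985.

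\bibitem[Cor76]{Coray}
D.~F. Coray.
\newblock Algebraic points on cubic hypersurfaces.
\newblock {\em Acta Arith.}, 30:267--296, 1976.

\bibitem[CT83]{CT83}
J.-L. Colliot-Th\'el\`ene.
\newblock Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces.
\newblock {\em Invent. Math.}, 71:1--20, 1983.

\bibitem[CTKS87]{CTKS}
J.-L. Colliot-Th\'el\`ene, D.~Kanevsky, and J.-J. Sansuc.
\newblock Arithm\'etique des surfaces cubiques diagonales.
\newblock In {\em Diophantine approximation and transcendence theory}, Lecture Notes in Math. 1290, pages 1--108. Springer, 1987.

\bibitem[CTS80]{CTS80}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc.
\newblock La descente sur les vari\'et\'es rationnelles.
\newblock In {\em Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers}, pages 223--237. Sijthoff \& Noordhoff, 1980.

\bibitem[CTS81]{CTS81}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc.
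\newblock On the Chow groups of certain rational surfaces: a sequel to a paper of S.~Bloch.
\newblock {\em Duke Math. J.}, 48:421--447, 1981.

\bibitem[CTSk26]{CTSk}
J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov.
\newblock Hasse principles from BSD for small Selmer corank, 2026.
\newblock \texttt{arXiv:2612.02859}.

\bibitem[CTSD94]{CTSD}
J.-L. Colliot-Th\'el\`ene and P.~Swinnerton-Dyer.
\newblock Hasse principle and weak approximation for pencils of Severi--Brauer and similar varieties.
\newblock {\em J. Reine Angew. Math.}, 453:49--112, 1994.

\bibitem[HB92]{HB}
D.~R. Heath-Brown.
\newblock The density of zeros of forms for which weak approximation fails.
\newblock {\em Math. Comp.}, 59:613--623, 1992.

\bibitem[HKT22]{HKT}
B.~Hassett, J.~Koll\'ar, and Yu.~Tschinkel.
\newblock Rationality of even-dimensional intersections of two real quadrics.
\newblock {\em Comment. Math. Helv.}, 97:183--207, 2022.

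\bibitem[HW16]{HW}
Y.~Harpaz and O.~Wittenberg.
\newblock On the fibration method for zero-cycles and rational points.
\newblock {\em Ann. of Math. (2)}, 183:229--295, 2016.

\bibitem[Kol02]{Kollar}
J.~Koll\'ar.
\newblock Unirationality of cubic hypersurfaces.
\newblock {\em J. Inst. Math. Jussieu}, 1:467--476, 2002.

\bibitem[Man86]{Manin}
Yu.~I. Manin.
\newblock {\em Cubic forms: algebra, geometry, arithmetic}.
\newblock North-Holland, second edition, 1986.

\bibitem[Sal88]{Sal}
P.~Salberger.
\newblock Zero-cycles on rational surfaces over number fields.
\newblock {\em Invent. Math.}, 91:505--524, 1988.

\bibitem[SD01a]{SDsol}
P.~Swinnerton-Dyer.
\newblock The solubility of diagonal cubic surfaces.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 34:891--912, 2001.

\bibitem[SD01b]{SDwa}
P.~Swinnerton-Dyer.
\newblock Weak approximation and $R$-equivalence on cubic surfaces.
\newblock In {\em Rational points on algebraic varieties}, Progr. Math. 199, pages 357--404. Birkh\"auser, 2001.

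\bibitem[SS91]{SS}
P.~Salberger and A.~N. Skorobogatov.
\newblock Weak approximation for surfaces defined by two quadratic forms.
\newblock {\em Duke Math. J.}, 63:517--536, 1991.

\bibitem[Tia15]{Tian}
Z.~Tian.
\newblock Weak approximation for cubic hypersurfaces.
\newblock {\em Duke Math. J.}, 164:1401--1435, 2015.

\end{thebibliography}

\end{document}
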